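\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym,theorem}
\theoremstyle{change}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
{\theorembodyfont{\rmfamily}\newtheorem{Num}[Thm]{}}
\newcommand{\proof}{\par\medskip\rm\emph{Proof. }}
\newcommand{\qed}{\hfill$\Box$}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\HP}{\mathbb H\mathrm P}
\newcommand{\bH}{\mathbf H}\newcommand{\bF}{\mathbf F}
\newcommand{\Zf}{\ZZ_{(5)}}
\begin{document}
\title{\bf Zoll metrics on look-alikes of the quaternionic projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

A Riemannian metric on a closed manifold is called \emph{Zoll} if its unit
speed geodesics are all periodic, with the same least period. By the theorem
of Bott and Samelson, completed by McCleary, a $1$-connected Zoll manifold has
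the integral cohomology ring of a compact symmetric space of rank one, see
Besse \cite{Be} Ch.~7 and Radeschi-Wilking \cite{RW}. It is an old problem
whether the manifold has to be diffeomorphic to this symmetric space.

The obvious candidates for a counterexample are the Eells-Kuiper planes
\cite{EK}, the $1$-connected closed smooth $8$-manifolds with
\[
H^\bullet(M;\ZZ)\cong\ZZ[x]/(x^3),\qquad \deg x=4 .
\]
There are infinitely many of them. Tang and Zhang \cite{TZ}, completing work
of B\'erard-Bergery, showed that each one has a metric for which the geodesics
through \emph{one} point are all simply closed and of equal length. We prove
that only $\HP^2$ has a Zoll metric.

\begin{center}\textbf{Main results.}\end{center}
{\em Let $M$ be a $1$-connected closed smooth $8$-manifold with the integral
cohomology ring of $\HP^2$. If $M$ admits a Zoll metric, then its first
Pontrjagin class is twice a generator of $H^4(M;\ZZ)$, and $M$ is diffeomorphic
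to $\HP^2$.

Consequently, a $2$-connected Zoll manifold of dimension $8$ is homeomorphic
to $S^8$ or diffeomorphic to $\HP^2$.}

\medskip
The geodesics may have self-intersections. The Cayley plane and the spaces
$\HP^n$, $n\ge3$, are not covered by our argument.

The reduction to the Pontrjagin class comes from Kramer's classification \cite{Kr} of manifolds which look
like projective planes. There, such a manifold is realized as a Thom space. Its
cohomology is so sparse that rational classes, together with their integrality
properties, identify the bundle and hence the manifold. We compute $p_1(M)$ from
the free loop space of $M$. A Zoll metric decomposes this space into infinitely
many Thom spaces, all of whose equivariant cohomology lies in odd degrees. We
show that the Thom classes satisfy an explicit recursion with two parameters.
Then we restrict them to the $5$-fold covered loops. The resulting congruences
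modulo powers of $5$ determine first the parameters, and then the Pontrjagin
class. One step is pure arithmetic and is carried out in an appendix.

\begin{center}\textbf{* * *}\end{center}
The closest earlier results concern Blaschke manifolds, a much more special
class of Zoll manifolds. Blaschke manifolds modelled on $\HP^2$ are
diffeomorphic to $\HP^2$; see Gluck-Warner-Yang \cite{GWY}, Kramer-Stolz
\cite{KS} and McKay's survey \cite{McK}, which also describes Reznikov's
computation of the cohomology of their spaces of geodesics. A recent preprint
\cite{OAI} proves that Blaschke manifolds are isometric to their models. For
Zoll manifolds with the cohomology of $\HP^2$, even the homotopy type seems to
have been unknown.

Several of our tools are taken from elsewhere. Equivariant Morse theory on the
free loop space is used as in Hingston \cite{Hi} and \cite{RW}. Lemma
\ref{Neg} is a bundle version of Bott's iteration formula \cite{Bo}, the
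operator $X$ in Section \ref{Tw} is an instance of Getzler's connection
\cite{Ge}, and Section \ref{Con} follows the treatment of level products in
Goresky-Hingston \cite{GH}. The idea that $p$-fold loops detect rational
characteristic classes was suggested by the $p$-adic Gamma classes of
Bai-Pomerleano-Seidel \cite{BPS}. The appendix solves a case of Dwork's
accessory parameter problem, cp.~Beukers \cite{Beu}.

\medskip
\textbf{Standing assumptions.} From now on, $M$ is a $1$-connected Zoll
manifold with cohomology ring $\ZZ[x]/(x^3)$, $\deg x=4$, whose geodesics have
least period $1$. We put $T=\RR/\ZZ$, write $Z_T$ for the Borel construction of
a $T$-space $Z$, and $H^\bullet_T(\mathrm{pt})=\ZZ[u]$. The representation
$\CC_j$ of weight $j$ has Chern class $ju$. The class $p_1$ has degree $4$. The
$5$-adic valuation is denoted $\nu$, and congruences between rational numbers
are meant in $\Zf$.

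\section{Preliminaries on the free loop space}

\begin{Num}\label{Geod}
The geodesic flow is a free $T$-action on the unit tangent bundle $UM$. Let
$\pi:UM\to G$ be the quotient map, and let $h\in H^2(G)=H_T^2(UM)$ be the image
of $u$. Then $G$ is a closed $1$-connected $14$-manifold. The nonzero groups
$H^i(UM;\ZZ)$ are $\ZZ,\ZZ,\ZZ/3,\ZZ,\ZZ$, for $i=0,4,8,11,15$. By the Gysin
sequence of $\pi$, the ring $H^\bullet(G;\ZZ)$ agrees in degrees $\le7$ with the
polynomial ring on $h$ and a lift $\xi$ of $x$. By Poincar\'e duality it is
torsion free and concentrated in even degrees. The Gysin sequence now shows
the following, for coefficients in $\Zf$ or $\QQ$ and any lift $\xi$: the
classes $h^i$ and $h^i\xi$ span $H^\bullet(G)$, and they satisfy no linear
relation in degrees $\le10$.
\end{Num}

\begin{Num}\label{Morse}
Let $L$ be the manifold of $H^1$-loops $T\to M$, and let $\|\gamma\|$ denote
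the square root of the energy $\int|\dot\gamma|^2$. The critical manifolds of
the energy are $M$ and, for $k\ge1$, the manifold $\Sigma_k\cong UM$ of
$k$-fold geodesics. They are nondegenerate, because all normal Jacobi fields
are periodic. Fix $\varepsilon>0$ such that $4\varepsilon$ is less than the
injectivity radius, and put $L^k=\{\|\gamma\|\le k+\varepsilon\}$. Up to
equivariant homotopy equivalence, $L^0$ is $M$, and $L^k$ is obtained from
$L^{k-1}$ by attaching the disk bundle $D(N_k)$ of the negative bundle $N_k$
over $\Sigma_k$, see \cite{Hi}, \cite{RW}. The space $(\Sigma_k)_T$ is the
circle bundle over $G\times BT$ with Euler class $h-ku$, so
\[
H_T^\bullet(\Sigma_k)=H^\bullet(G)[u]/(h-ku).
\]
Rationally, we identify this ring with $H^\bullet(G)$.
\end{Num}

\begin{Lem}\label{Neg}
There are a real vector bundle $A$ of rank $3$ and a complex vector bundle $E$
of rank $10$ over $G$ such that $N_1=\pi^*A$ and, equivariantly,
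\[
N_k\otimes\CC\cong(\pi^*A\otimes\CC)\oplus
\bigoplus_{j=1}^{k-1}\pi^*E\otimes\CC_j .
\]
In particular, $N_k$ has rank $10k-7$. In $H^4(UM;\ZZ)=H^4(M;\ZZ)$ we have
$c_2(\pi^*E)=-p_1(\pi^*A)-p_1(M)$.

\proof
For $v\in UM$ let $\mathcal H_\theta(v)$ be the space of complex normal fields
$V$ along the geodesic of $v$ with $V(t+1)=e^{2\pi i\theta}V(t)$. Let
$E_\theta(v)$ be the negative spectral subspace of the Jacobi operator. The
maps $V\mapsto e^{-2\pi i\theta s}V(\cdot+s)$ define a $T$-action which covers
the geodesic flow, so $E_\theta$ descends to $G$. For $0<\theta<1$ the Jacobi
operator has no kernel. These bundles are therefore all isomorphic to one
bundle $E$. Decomposing the $k$-periodic fields under translation by $1$, we get
$N_k\otimes\CC=\bigoplus_{j=0}^{k-1}E_{j/k}\otimes\CC_j$.

For $\theta=0,\frac12$ we may use real fields. The fields on $[0,1]$ which
vanish at both ends form a subbundle
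$\mathcal H^-\oplus K\oplus\mathcal H^+$ of $\mathcal H_\theta$ of codimension
$7$, decomposed here according to the sign of the index form. The null space
$K$ consists of the Jacobi fields with $V(0)=0$, so $K\cong v^\perp$. Let
$W_\theta$ be the orthogonal complement of $\mathcal H^-\oplus\mathcal H^+$ in
$\mathcal H_\theta$ with respect to the index form. It has rank $14$. Now $W_0$
contains all normal Jacobi fields and thus consists of them, whence
$N_1\cong\mathcal H^-$. On $W_{1/2}$ the form is nondegenerate, and $K$ is
totally isotropic of half the rank. So $K$ projects isomorphically onto the
negative part of $W_{1/2}$, and $\pi^*E\cong(N_1\oplus v^\perp)\otimes\CC$.

Let $\lambda$ be the rank of $N_1$. The other $N_k$ have rank at least
$2\lambda+7$, so $\lambda$ is the lowest degree in which
$H^\bullet(L,M;\ZZ/2)\ne0$. Since $\Omega M$ is $2$-connected with
$\pi_3(\Omega M)=\ZZ$, we have $\lambda=3$.
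\qed
\end{Lem}

\begin{Num}\label{Filt}
Let $t_k$ be an equivariant Thom class of $N_k$, and put
$F^k=H_T^\bullet(L,L^{k-1})$. The $t_k$ have odd degrees which tend to
infinity. Hence $F^k$ is concentrated in odd degrees $\ge10k-7$, and there are
exact sequences
\[
0\to F^{k+1}\to F^k\to H_T^\bullet(\Sigma_k)\,t_k\to0,
\]
for coefficients in any subring of $\QQ$. The coboundary of the pair $(L,M)$
is denoted $\delta$.
\end{Num}

\section{Twisted cohomology}\label{Tw}

Our first aim is to determine the extensions in \ref{Filt}. For this we deform
the differential. In Sections \ref{Tw}--\ref{Rec} the coefficients are
rational, and forms are Sullivan's polynomial forms.

\begin{Num}\label{Model}
The minimal model of $M$ is $\Lambda(x,y)$, with $dy=x^3$. By Vigu\'e-Poirrier
and Burghelea \cite{VB}, a model of $L_T$ is freely generated by forms
$u,x,y,\bar x,\bar y$ of degrees $2,4,11,3,10$, with
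\[
du=0,\quad dx=u\bar x,\quad dy=x^3+u\bar y,\quad d\bar x=0,\quad
d\bar y=-3x^2\bar x .
\]
On the fiber $L\subseteq L_T$ we have $u=0$, and we obtain the usual model of
the evaluation map $L\to M$. Since restriction of forms is surjective, we may
assume that $x$ and $y$ restrict on $L$ to pull-backs of forms on $M$.

Let $w$ be a variable of degree $-2$, and put $\partial=\partial/\partial w$.
For a $T$-invariant pair in $L$, let $\bH$ denote the cohomology of the
homogeneous power series in $w$, with relative forms on the Borel construction
as coefficients, for the differential $d_w=d+w\bar x$. The operators
\[
X=x+u\partial,\qquad Y=-\bar y+3x^2\partial+3xu\partial^2+u^2\partial^3
\]
commute with $d_w$, and $X^3-uY=[d_w,y]$. So they act on $\bH$, with
\[
Xw=wX+u,\qquad X^3=uY .
\]
Put $\bF^k=\bH(L,L^{k-1})$. Since $F^k$ lies in odd degrees, the spectral
sequence of the $w$-adic filtration degenerates. Thus $\bF^k$ lies in odd
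degrees, is $w$-adically complete and has no $w$-torsion, and
$\bF^k/w\bF^k=F^k$.
\end{Num}

\begin{Num}\label{Gauge}
On $M_T$ and on $D(N_k)_T$ we can write $\bar x=d\sigma$. Multiplication by
$e^{-w\sigma}$ carries $d$ to $d_w$ and gives isomorphisms
\[
\bH(M)=H^\bullet(M)[u][[w]],\qquad \bF^k/\bF^{k+1}=H^\bullet(G)[w]\,t_k .
\]
The form $\xi=x-u\sigma$ is closed, and the operators become
\begin{equation}\label{XY}
X=\xi+u\partial,\qquad Y=\eta+3\xi^2\partial+3\xi u\partial^2+u^2\partial^3,
\end{equation}
where $\eta=-\bar y-3x^2\sigma+3xu\sigma^2-u^2\sigma^3$ is closed and
$u\eta=\xi^3-dy$. Adding a multiple of $u$ to $\sigma$, we can make $\xi$
represent any given lift of the class $x$. On $M_T$ we choose $x$ itself. On
each $D(N_k)_T$ we choose the class $\xi\in H^4(G)$ of the next lemma.
\end{Num}

\begin{Lem}\label{First}
There is a lift $\xi\in H^4(G;\ZZ[\frac12])$ of $x$ with the following property.
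Write $p_1(A)/4=3(\alpha\xi+\beta h^2)$ and denote this class by $c^2$. Then,
for a suitable sign of $t_1$, the image of $\delta(1)$ in $\bF^1/\bF^2$ is
\[
\frac{\sinh wc}{c}\,t_1=\Bigl(w+\frac{w^3c^2}6+\cdots\Bigr)t_1 .
\]
The numbers $\alpha,\beta$ lie in $\ZZ[\frac16]$, and $\mu=3\alpha$ is an
integer.

\proof
Let $f:S(N_1)\to M$ be the attaching map. The space $S(N_1)_T$ is equivalent to
the $2$-sphere bundle $S(A)$ over $G$. Let $e$ be the Euler class of its
vertical tangent bundle, so $e^2=p_1(A)$. The primitives $\sigma$ on
$D(N_1)_T$ and on $M_T$ differ on $S(N_1)_T$ by a closed $2$-form $c$, with
$f^*x=\xi+uc$. We adjust the first primitive by a multiple of $u$, so that $c$
represents a multiple of $e$. This defines $\xi$.

The coboundary of the pair $(D(N_1),S(N_1))$ is integration over the fiber,
followed by the Thom isomorphism. So $\delta(1)$ maps to
$\pm(\int_{S^2}e^{wc})\,t_1$. Modulo $w^2$ we have $\delta(1)=w\bar x$, and
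$\bar x$, the transgression of $x$, generates $H^3(L,M;\ZZ)$. Hence
$\int_{S^2}c=\pm1$ and $c=\pm e/2$, which gives the formula. The class
$2\xi=\int_{S^2}e\,f^*x$ is integral. Finally, $UM$ is $3$-connected, so
$\pi^*A$ has a spin structure and $p_1(\pi^*A)=4\mu x$ is divisible by $4$.
\qed
\end{Lem}

We put $\Delta=\alpha^2-\beta$ and define polynomials in $\xi,h$ by
\begin{equation}\label{QR}
\begin{gathered}
\ell=\Delta\xi+\alpha\beta h^2,\qquad Q=\xi^2+\alpha h^2\xi+\beta h^4,\\
R=\xi^3-9h^4\ell=(\xi-\alpha h^2)Q-8h^4\ell .
\end{gathered}
\end{equation}

\begin{Lem}\label{Ring}
On $(\Sigma_k)_T$ the form $\eta$ represents $\eta_k=9kh^3\ell$. Moreover,
$H^\bullet(G)=\QQ[\xi,h]/(Q,R)$, and $\beta\ne0$.

\proof
In $\bH(M)$ we have $uY1=x^3=0$, so $Y1=0$. Thus $Y$ annihilates
$\sinh(wc)/c$. By \eqref{XY}, the coefficients of $w^0$ and $w^1$ give
$3\xi^2+h^2c^2=0$ and $\eta=-3h\xi c^2$ in $H^\bullet(G)$. So $Q=0$, and
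$\eta$ represents $9h^3\ell$ if $k=1$.

For arbitrary $k$, write the class of $\eta$ as a linear combination $\eta_k$
of $u^3\xi$ and $u^5$. Choose forms $\kappa,\chi$ on $D(N_k)_T$ with
\begin{equation}\label{Prim}
d\kappa=Q(\xi,ku),\qquad d\chi=\eta-\eta_k .
\end{equation}
Then $d(y+u\chi)=\xi^3-u\eta_k$, and
\[
d(y+u\chi-\xi\kappa)=-u\bigl(\eta_k+k(\alpha h\xi^2+\beta h^3\xi)\bigr).
\]
So the class in brackets is, up to a fixed sign, the image of
$[y-x\kappa]\in H^{11}(UM)$ under the Gysin map of $\Sigma_k$. On $UM$ the form
$\kappa$ is a primitive of $x^2$, and $H^7(UM)=0$, so $[y-x\kappa]$ does not
depend on $k$. The Gysin map of $\Sigma_k$ is $k$ times that of $\Sigma_1$.
Hence $\eta_k=k\eta_1$.

For $k=1$, the forms $u,\xi,\kappa,y+u\chi$ define a map from the Koszul
complex of $(Q,R)$ to the forms on $(\Sigma_1)_T$. Modulo $u$ this is the
standard model of the sphere bundle $UM$, so it is a quasi-isomorphism. Since
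$H^\bullet(G)$ has finite dimension, $(Q,R)$ is a regular sequence and the
presentation follows. For $\beta=0$, both $Q$ and $R$ would be divisible by
$\xi$.
\qed
\end{Lem}

\begin{Lem}\label{Acyc}
The map $\delta:\bH(M)[w^{-1}]\to\bF^1[w^{-1}]$ is an isomorphism.

\proof
On $\Omega M$ the cohomology of $d_w$ is $\bar x\,\QQ[\bar y]$. Filtering by the
three cells of $M$, we see that the nonequivariant $d_w$-cohomology of $L$
vanishes in degrees $\le2$. So an equivariant cocycle of degree $\le2$ in the
model \ref{Model} is a coboundary plus $u$ times a cocycle. This step can be
repeated, and the resulting series converges, since in a fixed degree high
powers of $u$ come with high powers of $w$. Thus $\bH(L)$ vanishes in degrees
$\le2$. As $w$ has negative degree, $\bH(L)[w^{-1}]=0$.
\qed
\end{Lem}

\begin{Num}\label{Lifts}
Substituting $X$ for $\xi$ and $ku$ for $h$, we obtain operators $Q_k$, $R_k$
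and $\eta_k$, with $R_k=u(Y-\eta_k)$ on $\bH$. Put $C=3(\alpha X+\beta u^2)$ and
\[
\mathsf S=\sum_j\frac{w^{2j+1}C^j}{(2j+1)!},\qquad
\mathsf C=\sum_j\frac{w^{2j}C^j}{(2j)!} .
\]
The operator $w^{-1}\mathsf S-1$ raises the $w$-adic order. By Lemma
\ref{First} there is therefore a lift $U_1\in\bF^1$ of $t_1$ with
$\delta(1)=\mathsf SU_1$. For $k\ge2$, let $U_k\in\bF^k$ be a homogeneous lift
of a nonzero rational multiple of $t_k$. We say that the operator
$(uw)^jw^{2i}X^i$ has \emph{order} $i+j$.
\end{Num}

\begin{Prop}\label{Ops}
These multiples can be chosen in such a way that
\[
Q_kU_k=w\Gamma_kU_{k+1},\qquad (Y-\eta_k)U_k=\Psi_kU_{k+1}
\]
for all $k\geq 1$, where
\[
\Gamma_k=1+\gamma_kuw+\gamma_k'w^2X+\cdots,\qquad
\Psi_k=\psi^0_k+\psi_kuw+\psi_k'w^2X+\cdots .
\]
The dots stand for series of terms of order $\ge2$.

\proof
Every homogeneous element of $\mathcal O=\QQ[u][[w]][w^{-1}]$ is a power of $w$
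times a power series in $uw$. So $\mathcal O$ is a graded discrete valuation
ring with uniformizer $u$. By Lemma \ref{Acyc} and \ref{Gauge}, each
$K^k=\bF^k[w^{-1}]$ is free of rank $3$ over $\mathcal O$. Also,
$X^3K^k\subseteq uK^k$.

Suppose that $K^k$ is cyclic over the ring generated by $\mathcal O$ and $X$,
as is the case for $k=1$. Then $K^k/uK^k$ is free of rank one over
$\QQ[w^{\pm1}][X]/(X^3)$. The element $U_k$ does not lie in $uK^k+XK^k$, as one
sees in $K^k/K^{k+1}$. So $U_k,XU_k,X^2U_k$ is an $\mathcal O$-basis of $K^k$.
By Lemma \ref{Ring}, the submodule $K^{k+1}$ is generated by $Q_kU_k$ and
$R_kU_k$. By \eqref{XY} we have $(Y-\eta_k)U_k\in K^{k+1}$, so
$R_kU_k\in uK^{k+1}$. By Nakayama's Lemma, $K^{k+1}$ is generated by $Q_kU_k$
alone, and the induction continues.

Now expand $w^{-1}Q_kU_k$ and $(Y-\eta_k)U_k$, which have the degree of
$U_{k+1}$, in the basis of $K^{k+1}$. The first element is a generator, so its
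constant term is nonzero and can be scaled to $1$.
\qed
\end{Prop}

\section{Concatenation of loops}\label{Con}

The coefficients $\gamma_k'$ and $\psi_k'$ survive when we put $u=0$. They can
therefore be computed without the circle action, where loops can be multiplied.

\begin{Num}\label{Restr}
No geodesic loop has length in $(k,k+4\varepsilon]$, since a geodesic returns
to its initial vector at time $k$. The fiberwise gradient flow thus shows that
$L^k\to M$ is locally fiber homotopy trivial, and that its fiber homotopy type
does not change if $\varepsilon$ is replaced by $4\varepsilon$.

We pull everything back along a generator $S^4\to M$ of $\pi_4(M)$ and indicate
this by a prime. Then $L'^k$ is obtained from $L'^{k-1}$ by attaching a disk
bundle over $\Sigma'$, an $S^7$-bundle over $S^4$. Using a triangulation of
$S^4$, we may assume that the forms $x^2$ and $y$ vanish on $L'$. So $\bar x$
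and $\bar y$ are closed on $L'$, and
$H^\bullet(L')=\QQ[x]/(x^2)\otimes\Lambda(\bar x,\bar y)$.

Let $v$ be an exterior variable of degree $-9$. On $L'$ we use the differential
$d+w\bar x+v\bar y$. On a space with $H^2=H^3=H^9=H^{10}=0$, such a twist can be
removed as in \ref{Gauge}, and the resulting isomorphism in cohomology does not
depend on the choice of primitives. This applies to $S^4$, to $\Sigma'$ and to
$\Sigma'\times_{S^4}\Sigma'$. So the twisted cohomology $\mathcal E^k$ of
$(L'^k,L'^{k-1})$ is a free module over $B=\QQ[x,w,v]/(x^2,v^2)$. It has a
basis $n_0=1$ for $k=0$, and $m_k=\pm t_k$, $n_k=\pm\kappa_0t_k$ for $k\ge1$,
where $\kappa_0\in H^7(\Sigma')$ restricts to an integral generator on $S^7$.

On the fiber $\Omega M$, the elements $m_k$ and $n_k$ give integral generators
of $H^{10k-7}$ and $H^{10k}$. The Adams-Hilton model \cite{AH} of
$M\simeq S^4\cup e^8$ depends only on the Hopf invariant. So the Pontrjagin
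ring of $\Omega M$ is that of $\Omega\HP^2$, namely $\Lambda[a]\otimes\ZZ[b]$
with $\deg a=3$ and $\deg b=10$. We choose the signs so that $m_k,n_k$ are dual
to $ab^{k-1},b^k$.

For reasons of degree, the coboundaries
$\delta':\mathcal E^k\to\mathcal E^{k+1}$ have the form
\[
\delta'n_k=wg_k\,m_{k+1}+v\tilde g_k\,n_{k+1},\qquad
\delta'm_k\in vf_k\,m_{k+1}+Bn_{k+1},
\]
with $g_k,\tilde g_k,f_k\in\QQ+\QQ w^2x$.
\end{Num}

\begin{Lem}\label{Leib}
We have $g_k=\pm g_0$, and each $f_k$ is an integer multiple of $\tilde g_0$.

\proof
Concatenate loops $\gamma_1,\gamma_2$ by dividing the parameter interval in the
ratio $(\|\gamma_1\|+\varepsilon):(\|\gamma_2\|+\varepsilon)$. The result has
norm at most $\|\gamma_1\|+\|\gamma_2\|+2\varepsilon$. By \ref{Restr} we obtain
a filtered map $q:L'^1\times_{S^4}L'\to L'$, where the source is filtered by
the sum of the two levels. We pull back the twist along $q$. The graded pieces
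of the source are then the modules $\mathcal E^i\otimes_B\mathcal E^j$, for
$i=0,1$. In the degrees of $m_k$ and $n_k$, their untwisted versions with
$i+j=k$ inject into the cohomology of the fiber. So the Pontrjagin ring gives
\[
q^*n_k=n_0\otimes n_k+n_1\otimes n_{k-1},\qquad
q^*m_k=n_0\otimes m_k+m_1\otimes n_{k-1}+n_1\otimes m_{k-1},
\]
where $m_0=0$.

The classes $\bar x,\bar y$ vanish on each $\Sigma_j'$. By the K\"unneth
formula over $H^\bullet(S^4)$, the twist on $L'^1\times_{S^4}\Sigma'_k$ is
therefore cohomologous to the twist of the first factor. Likewise, the twist on
$\Sigma_1'\times_{S^4}L'^k$ is cohomologous to that of the second factor. Hence
the two components of the coboundary into $\mathcal E^1\otimes_B\mathcal E^k$
are $\delta'\otimes1$ and $1\otimes\delta'$, up to the usual signs.

Now $q^*$ commutes with coboundaries. Apply this to $n_k$ and compare the
coefficients of $m_1\otimes n_k$; this gives $g_k=\pm g_0$. Apply it to $m_k$
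and compare the coefficients of $n_1\otimes m_k$; this gives
$f_k=\pm\tilde g_0\pm f_{k-1}$, where $f_0=0$.
\qed
\end{Lem}

\begin{Prop}\label{Non}
For all $k\ge1$, the element $U_k$ lifts $\pm3^{1-k}t_k$, and
\[
\gamma_k'=\tfrac12\alpha,\qquad\psi_k'=\tfrac32\alpha\,\psi_k^0 .
\]

\proof
Suppose that $U_k$ lifts $r_kt_k$, and let $U$ be a cocycle representing
$U_k/r_k$. On the pair $(D(N_k),S(N_k))$ we can write
$U=e^{-w\sigma}\Theta+d_w\zeta$, where $\Theta$ is a Thom form. By
\eqref{XY} and \eqref{Prim}, the cocycles $Q_kU$ and $(Y-\eta_k)U$ have there
the primitives
\[
e^{-w\sigma}\kappa\Theta+Q_k\zeta\qquad\text{and}\qquad
e^{-w\sigma}\chi\Theta+(Y-\eta_k)\zeta .
\]
Extend these to relative cochains $\zeta_1,\zeta_2$ on $(L,L^{k-1})$. The two
classes in $\bF^{k+1}$ are represented by $Q_kU-d_w\zeta_1$ and
$(Y-\eta_k)U-d_w\zeta_2$.

On $L'$ we have $u=x^2=0$, so $Q_k=0$ and $Y-\eta_k=-\bar y$. The first cocycle
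becomes $-d_w\zeta_1$, which represents $-\delta'(\kappa t_k)$ modulo $v$. Since
$d\kappa=x^2$ on $UM$ and the Euler class of $M$ is $\pm3x^2$, the form
$\kappa$ represents $\pm\kappa_0/3$ on $\Sigma'$. For the second cocycle, note
that $d\chi=-\bar y$ on $\Sigma'$. On the disk bundle, $U-v\zeta_2$ equals
$e^{-w\sigma}(1-v\chi)\Theta+(d_w+v\bar y)\zeta$, and so it represents
$t_k\in\mathcal E^k$. Its coboundary is $v(\bar yU+d_w\zeta_2)$, which is $-v$
times the second cocycle. Thus
\[
\frac{r_{k+1}}{r_k}(1+\gamma_k'w^2x)=\pm\frac{g_k}3,\qquad
\frac{r_{k+1}}{r_k}(\psi_k^0+\psi_k'w^2x)=\pm f_k .
\]
By Lemma \ref{First}, $g_0=\pm(1+\frac12\alpha w^2x)$. Lemma \ref{Leib} now
gives the claims about $r_k$ and $\gamma'_k$. It also shows that the pairs
$(\psi_k^0,\psi_k')$ lie on one line through the origin.

It remains to compute this pair for $k=1$. From $Xw=wX+u$ we get the operator
identity
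\[
X^3\mathsf S=\mathsf S\,(X^3+3u^2XC)+u\,\mathsf C\,(3X^2+u^2C)
=\mathsf S\,(R_1+9\alpha u^2Q_1)+3u\,\mathsf C\,Q_1 .
\]
The left side annihilates $U_1$, because $X^3\delta(1)=0$. We apply the right
side to $U_1$, divide by $u$ and reduce modulo $uK^2$. This gives
$(\mathsf S\Psi_1+3w\mathsf C\Gamma_1)U_2\equiv0$. Since
$w^{-1}\mathsf S\equiv\Gamma_1$ and $\mathsf C\equiv1+\frac32\alpha w^2X$ modulo
$(u,X^2)$, we find $(\psi_1^0,\psi_1')=-3(1,\frac32\alpha)$.
\qed
\end{Prop}

\section{The recursion for the Thom classes}\label{Rec}

\begin{Lem}\label{Coeff}
For $k\ge1$ we have $\psi_k^0=-3k$, $\gamma_k=-\frac32\alpha k$ and
$\psi_k=-\frac92\alpha k(k+1)$.

\proof
Put $x=0$ and $u=1$ in $\bH(M)$. By Lemma \ref{Acyc} this defines a map
$\bF^1\to\QQ((w))$, which carries $X$ to $\partial$. Let $\varphi_k$ be the
image of $U_k$. An operator of order $i$ raises the order of a Laurent series by
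at least $i$. From $\mathsf S\varphi_1=1$ and
$Q_k\varphi_k=w\Gamma_k\varphi_{k+1}$ we see inductively that $\varphi_k$ is a
nonzero multiple of
\[
w^{2-3k}(1+z_kw+\cdots),\qquad\text{with }z_1=\tfrac12\alpha .
\]
We compare the first two coefficients in the equations
$Q_k\varphi_k=w\Gamma_k\varphi_{k+1}$ and $R_k\varphi_k=\Psi_k\varphi_{k+1}$.
Only the terms $\partial^2+\alpha k^2\partial$ of $Q_k$ and $\partial^3$ of $R_k$
contribute. The leading coefficients give $\psi_k^0=-3k$. With Proposition
\ref{Non}, the next ones give
\begin{align}
\frac{(3-3k)z_k+\alpha k^2}{1-3k}&=z_{k+1}+\gamma_k-\tfrac12\alpha(3k+1),
\label{E1}\\
(3-3k)z_k&=-3kz_{k+1}+\psi_k+\tfrac92\alpha k(3k+1).\label{E2}
\end{align}
Since $Q_k$ and $R_k$ commute, we have also
$R_kw\Gamma_kU_{k+1}=uQ_k\Psi_kU_{k+1}$. Take the coefficient of $w^0$ in
$\bF^{k+1}/\bF^{k+2}$. It lies in $H^{10}(G)$, which has the basis
$u^3\xi,u^5$. Modulo $u^5$ we obtain
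\[
3u\xi^2+(6\gamma_k+3\alpha)u^3\xi
=-3k(u\xi^2+\alpha k^2u^3\xi)+(2\psi_k-9\alpha k)u^3\xi .
\]
On $\Sigma_{k+1}$ we have $u\xi^2\equiv-\alpha(k+1)^2u^3\xi$ modulo $u^5$, so
\begin{equation}\label{E3}
6\gamma_k-2\psi_k=9\alpha k^2 .
\end{equation}
Given $z_k$, the linear system \eqref{E1}--\eqref{E3} has a unique solution
$(z_{k+1},\gamma_k,\psi_k)$; its determinant is $\pm6(k+1)$. For
$z_k=\frac12\alpha k(2k-1)$, the solution consists of
$z_{k+1}=\frac12\alpha(k+1)(2k+1)$ and the values in the statement. The claim
follows by induction.
\qed
\end{Lem}

We return to ordinary equivariant cohomology. Let $a_k,a_k'\in F^k$ be the
images of $8^{1-k}U_k$ and $8^{1-k}XU_k$. They lift $\pm24^{1-k}t_k$ and $\xi$
times this class. Such lifts are unique, since $F^{k+1}$ starts in degree
$10k+3$. In particular, $a_k$ and $a_k'$ are defined over $\Zf$.

\begin{Thm}\label{RecThm}
Put $h=ku$ and $J_k=\frac32k(k+1)(2k+1)$. Then $\delta x=ua_1$,
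$\delta(x^2)=2ua_1'$, and
\begin{align}
(3k+1)u\,a_{k+1}&=h^4(\Delta a_k'+\alpha\beta h^2a_k),\label{R1}\\
(3k+2)u\,a_{k+1}'+\alpha J_ku^3a_{k+1}&=\beta h^6(\alpha a_k'+\beta h^2a_k).
\label{R2}
\end{align}

\proof
We compute modulo $w$. The first two formulas follow by applying $X$ and $X^2$
to $\delta(1)=\mathsf SU_1$. Proposition \ref{Ops} gives $Q_kU_k\equiv0$ and
\begin{align*}
XQ_kU_k&\equiv uU_{k+1},& X^2Q_kU_k&\equiv2u(X+\gamma_ku^2)U_{k+1},\\
R_kU_k&\equiv-3kuU_{k+1},& XR_kU_k&\equiv u(-3kX+\psi_ku^2)U_{k+1}.
\end{align*}
By \eqref{QR} we have $(X-\alpha h^2)Q_k-R_k=8h^4\ell$. Applied to $U_k$, this
is \eqref{R1}. Multiply the same identity by $X+\alpha h^2$, and use
$(\xi+\alpha h^2)\ell=\Delta Q+\beta h^2(\alpha\xi+\beta h^2)$. This gives
\eqref{R2}, because $2\gamma_k-\psi_k+3\alpha k^3=\alpha J_k$ by Lemma
\ref{Coeff}.
\qed
\end{Thm}

Solving for $a_k,a_k'$ and putting $u=1$, we obtain
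\begin{equation}\label{Inv}
\beta^3k^8\binom{a_k}{a_k'}=M_k\binom{a_{k+1}}{a_{k+1}'},
\end{equation}
where
\[
M_k=\begin{pmatrix}
\alpha(\beta k^2(3k+1)-\Delta J_k)&-\Delta(3k+2)\\
\beta k^2(\alpha^2J_k-\beta k^2(3k+1))&\alpha\beta k^2(3k+2)
\end{pmatrix}.
\]

\section{Five-fold loops}

\begin{Num}\label{Fix}
Let $L_5\subseteq L$ be the fixed set of the subgroup of order $5$ in $T$. It
is a copy of $L$, with $T$ acting through the fifth power, and its critical
manifolds are $M$ and the $\Sigma_{5l}$. Pulling back $a_l,a_l'$ along this
identification, we obtain classes $b_l,b_l'$ on $L_5$. They satisfy the
relations of Theorem \ref{RecThm}, with $5u$ in place of $u$.

By Goodwillie's theorem \cite{Go}, $H_T^\bullet(L;\QQ)[u^{-1}]=\QQ[u^{\pm1}]$.
So $\delta x,\delta(x^2)$ is a basis of $H_T^\bullet(L,M;\QQ)[u^{-1}]$ over
$\QQ[u^{\pm1}]$, and similarly for $L_5$. Restriction to $L_5$ preserves this
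basis. We put $u=1$ and regard $a_k,a_k',b_l,b_l'$ as vectors in $\QQ^2$. These
vectors depend only on $\alpha$ and $\beta$. Since $\beta\ne0$, each pair
$b_l,b_l'$ is a basis. For $k=5^r$, $r\ge1$, we define a matrix
$\Phi=\Phi(k)$ by
\[
a_k=\Phi_{00}b_{k/5}+\Phi_{01}b'_{k/5},\qquad
a_k'=\Phi_{10}b_{k/5}+\Phi_{11}b'_{k/5}.
\]
Let $e\in H_T^\bullet(\Sigma_k;\Zf)$ be the Euler class of the complement of
the fixed subbundle of $N_k$. By \ref{Geod}, every relation between the $h^i$
and $h^i\xi$ is a multiple of $h^4$. So $u\mapsto1$, $h\mapsto k$ defines a
ring homomorphism
\[
H_T^\bullet(\Sigma_k;\Zf)\to(\ZZ/k^3)[\xi]/(\xi^2+\alpha k^2\xi).
\]
Let $e_0+e_1\xi$ be the image of $e$. Finally, write $c_2(\pi^*E)=\lambda x$.
\end{Num}

\begin{Lem}\label{Euler}
The number $e_0$ is a unit, and $2e_1/e_0\equiv\lambda Z_k\pmod{k^2}$, where
$Z_k=\sum j^{-2}$, the sum being taken over $0<j<k$ with $5\nmid j$. Moreover,
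$\nu(Z_k)=r$.

\proof
By Lemma \ref{Neg}, $e^2=\pm\prod_j\sum_sc_s(E)(ju)^{10-s}$, with $j$ in the
same range. Modulo $k^2$ we have $\xi^2=0$. The classes $c_1,c_2,c_3$ of $E$
then map to $\lambda'k$, $\lambda\xi$, $\lambda''k\xi$, for certain
$\lambda',\lambda''\in\Zf$, and the higher Chern classes map to $0$. So $e_0$
is a unit, and
\[
2e_1/e_0\equiv\lambda Z_k+k(\lambda''-\lambda\lambda')\sum j^{-3}\pmod{k^2}.
\]
The last sum is divisible by $k$, as one sees by pairing $j$ with $k-j$.

We have $Z_5=205/144$. Expanding $(j+ik)^{-2}$ for $i=0,\dots,4$ gives
\[
Z_{5k}\equiv5Z_k-20k\sum j^{-3}+90k^2\sum j^{-4}\pmod{k^3}.
\]
Thus $Z_{5k}\equiv5Z_k\pmod{25k}$, and $\nu(Z_k)=r$ by induction.
\qed
\end{Lem}

\begin{Prop}\label{Frob}
For $k=5^r$, the entries of $\Phi$ lie in $\Zf$, the entry $\Phi_{00}$ is a
unit, and
\[
\Phi_{10}\equiv0\pmod{k^3},\qquad
\Phi_{11}\equiv\Phi_{00},\quad 2\Phi_{01}/\Phi_{00}\equiv\lambda Z_k\pmod{k^2}.
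\]

\proof
Put $l_0=k/5$, and let $\Lambda_l\subseteq\QQ^2$ be the $\Zf$-span of
$b_l,b_l'$. We claim that $\Lambda_l\subseteq k^3\Lambda_{l_0}$ for $l>l_0$.
By \eqref{R1} and \eqref{R2} with $u=5$,
\[
b_{l+1}\in\frac{5^3l^4}{3l+1}\Lambda_l,\qquad
b'_{l+1}\in\frac{5^5l^4}{(3l+1)(3l+2)}\Lambda_l .
\]
This proves the claim for $l_0+1$. In the next $j$ steps, the numerators
contribute $5^{3j}$. The denominators are distinct numbers $3l_0+i$, with
$4\le i\le3j+2$. Since $l_0$ is a power of $5$, we have
$5^{\nu(3l_0+i)}\le4i$. The valuation of a product of $n$ consecutive integers
is at most $\nu((n-1)!)$ plus the largest valuation of a factor. So the
denominators contribute at most $(3j-2)/4+\log_5(12j+8)\le3j$, and the claim
follows.

By \ref{Geod} and \ref{Filt}, applied to $L_5$, the $\Zf[u]$-module
$H_T^\bullet(L_5,L_5\cap L^{k-1};\Zf)$ is generated by the $b_l,b_l'$ with
$l\ge l_0$. Those with $l>l_0$ generate the kernel of the map to the first
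graded piece. The Thom class of $N_k$ restricts to $e$ times the Thom class of
the fixed subbundle. So $a_k$ and $a_k'$ map in this piece to $e$ and $e\xi$
times the class of $b_{l_0}$, up to a common unit of $\Zf$. By the claim,
$\Phi$ is congruent modulo $k^3$ to this unit times
\[
\begin{pmatrix}e_0&e_1\\0&e_0-\alpha k^2e_1\end{pmatrix}.
\]
Now apply Lemma \ref{Euler}.
\qed
\end{Prop}

\section{The classification}

The congruences for $\Phi_{10}$ and $\Phi_{11}$ involve only $\alpha$ and
$\beta$. We show in the appendix that they have the following consequence.

\begin{Prop}\label{Arith}
We have $\beta=-\frac34\alpha^2$.
\end{Prop}

\begin{Lem}\label{Par}
For a suitable sign of $x$, we have $\alpha=\frac13$ and $\beta=-\frac1{12}$.

\proof
The class $a_1$ is integral and $H^{16}(G;\ZZ)=0$, so $u^8a_1$ is an integral
element of $F^2$. It maps to $u\omega t_2$ for some
$\omega\in H^4_T(\Sigma_2;\ZZ)$, because $H^6(UM;\ZZ)=0$. By the first row of
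\eqref{Inv}, the restriction of $\omega$ to $UM$ is $\pm5\Delta/(24\beta^3)$
times $x$. By Proposition \ref{Arith} we have $\beta=-\mu^2/12$ and
$\Delta=7\mu^2/36$. Thus $70/\mu^4$ is an integer. Since $\mu$ is an integer,
$\mu=\pm1$. Changing the sign of $x$ changes the sign of $\mu$.
\qed
\end{Lem}

\begin{Thm}
We have $p_1(M)=\pm2x$, and $M$ is diffeomorphic to $\HP^2$.

\proof
Everything proved so far applies also to $\HP^2$ with its symmetric metric. Let
$\lambda_0$ be the value of $\lambda$ for this metric. By Lemma \ref{Par}, both
manifolds have the same matrices $\Phi(5^r)$. Proposition \ref{Frob} gives
$(\lambda-\lambda_0)Z_k\equiv0\pmod{k^2}$, for $k=5^r$. Since $\nu(Z_k)=r$, the
integer $\lambda-\lambda_0$ is divisible by every power of $5$, and so it
vanishes. By Lemma \ref{Neg}, $p_1(M)=-(\lambda+4)x$. This coefficient is thus
the same as for $\HP^2$, namely $\pm2$.

By Kramer \cite{Kr}, a $1$-connected closed $8$-manifold with the cohomology of
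$\HP^2$ is determined up to homeomorphism by $p_1^2[M]$ and its
Kirby-Siebenmann class. The latter vanishes for smooth manifolds, so $M$ is
homeomorphic to $\HP^2$. By Kramer-Stolz \cite{KS}, a smooth manifold of this
kind is determined by $p_1^2[M]$ even up to diffeomorphism.
\qed
\end{Thm}

The second main result follows from the Bott-Samelson theorem and the
generalized Poincar\'e conjecture.

\section{Appendix: the parameter of the recursion}

We prove Proposition \ref{Arith}. The proof uses only Theorem \ref{RecThm} and
Proposition \ref{Frob}. Put $\tau=\alpha^2/\beta$; we have to show that
$\tau=-\frac43$.

\begin{Lem}\label{Mod5}
The numbers $\alpha,\beta$ are units in $\Zf$, and $\tau\equiv-\frac43\pmod5$.

\proof
Put $S=M_1M_2M_3M_4$. We have $a_1=5b_1$ and $a_1'=5b_1'$, so \eqref{Inv} gives
$S\,\Phi(5)=5\cdot4!^8\beta^{12}$. Since $\det M_k=\beta^3k^4(3k+1)(3k+2)$ and
$\det\Phi(5)$ is a unit, taking determinants shows that $\beta$ is a unit. By
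Proposition \ref{Frob},
\begin{equation}\label{Sc}
S_{10}\equiv0\pmod{5^4},\qquad S_{00}\equiv S_{11}\pmod{5^3}.
\end{equation}
By homogeneity, $S_{00}$, $S_{11}$ and $S_{10}/\alpha$ are $\beta^6$ times
polynomials $s_{00},s_{11},s_{10}\in\ZZ[\tau]$. To compute them we may put
$\beta=1$. Then
\begin{align*}
M_1M_2&=\begin{pmatrix}
405\tau^3-2142\tau^2+2409\tau-560&\alpha(\tau-1)(72\tau-264)\\
\alpha(-405\tau^2+1737\tau-852)&-72\tau^2+264\tau-32\end{pmatrix},\\
M_3M_4&\equiv\begin{pmatrix}
20\tau^3-68\tau^2+\tau+17&\alpha(\tau-1)(14\tau+12)\\
\alpha(-55\tau^2+57\tau-27)&-\tau^2+17\tau+35\end{pmatrix}\pmod{125}.
\end{align*}
Multiplying out, we find that all coefficients of $s_{00}$ and $s_{11}$ are
divisible by $5$, and that
\[
s_{10}\equiv5(3\tau^4+3\tau^3+3\tau^2+1)\pmod{25}.
\]
For $\tau\equiv3,4\pmod5$ this contradicts the first congruence in \eqref{Sc}.
For $\tau\equiv1\pmod5$ we get $s_{00}\equiv15$ and $s_{11}\equiv10\pmod{25}$,
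which contradicts the second. For $\tau\equiv0\pmod5$, the first congruence
forces $\alpha\equiv0\pmod{125}$. Then $s_{00}\equiv105$ and
$s_{11}\equiv5\pmod{125}$, again a contradiction. So
$\tau\equiv2\equiv-\frac43\pmod5$.
\qed
\end{Lem}

\begin{Num}\label{Scalar}
Let $p(k),p'(k)$ be the coefficients of $\delta x$ in the vectors $a_k,a_k'$,
so $p(1)=1$ and $p'(1)=0$. By homogeneity, the corresponding coefficients of
$b_l,b_l'$ are $5^{5l-6}p(l)$ and $5^{5l-4}p'(l)$. Proposition \ref{Frob} and
induction on $r$ give
\begin{equation}\label{Rho}
p(k)\ne0\quad\text{and}\quad p'(k)/p(k)\in5k^2\Zf,\qquad\text{for }k=5^r.
\end{equation}
Define
\[
v_n=p(n+1)\Bigl(\frac2{\alpha\beta}\Bigr)^n\prod_{j=1}^n\frac{9j^2-1}{j^7}.
\]
Eliminating $p'$ from \eqref{R1} and \eqref{R2}, we obtain $v_0=1$, $v_1=4$ and
\begin{equation}\label{Ap}
(n+1)^3v_{n+1}=(2n+1)\bigl((9-3\tau)n(n+1)+4\bigr)v_n
-\frac4\tau\,n(9n^2-1)v_{n-1}.
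\end{equation}
From \eqref{R1} and \eqref{Rho} we get, for $k=5^r$ and $r\ge1$,
\begin{equation}\label{Cond}
kv_k=c\,v_{k-1}\qquad\text{for some }c\equiv-2\pmod5 .
\end{equation}
\end{Num}

\begin{Num}\label{Coop}
For $\tau=-\frac43$, the solution of \eqref{Ap} is Cooper's sequence \cite{Co}
\[
s_n=\sum_j\binom nj^2\binom{2j}n\binom{n+j}j=1,4,48,760,13840,\dots
\]
By Malik-Straub \cite{MS} it satisfies the Lucas congruences
$s_{5m+i}\equiv s_ms_i\pmod5$, for $0\le i<5$. For its generating function
$V_0$, this says that
\begin{equation}\label{Lucas}
V_0(t)\equiv(1-t-2t^2)\,V_0(t^5)\pmod5 .
\end{equation}
For $n\ge2$ we can rewrite the sum as
\[
s_{n-1}=\frac{2n}{n-1}\sum_{j=1}^{n-1}\binom{n-1}j^2\binom{2j-1}{n-2}
\binom{n-1+j}{j-1}.
\]
Hence $s_{n-1}\in n\Zf$ for all $n\ge1$. For $n=k=5^r$, Lucas' theorem shows
that only the term $j=(k-1)/2$ is nonzero modulo $5$, and that it is congruent
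to $1$. Thus $s_{k-1}/k\equiv-2$, while $s_k\equiv4\pmod5$. So $(s_n)$
satisfies \eqref{Cond}, too.
\end{Num}

\begin{Num}\label{ODE}
From now on a prime denotes the operator $t\,d/dt$. Put
\[
D=1-2(9-3\tau)t+\frac{36}\tau t^2,\qquad P=\sqrt D,\qquad
I=2t-\frac8\tau t^2 .
\]
Let $f\in1+t\QQ[[t]]$ be the solution of $(Pf')'=If/P$. Then $V=f^2$ satisfies
\[
DV'''+\tfrac32D'V''+(\tfrac12D''-4I)V'-2I'V=0,
\]
which is the recursion \eqref{Ap}. So $f^2=\sum v_nt^n$. A subscript $0$ on
these series refers to $\tau=-\frac43$, and a dot denotes the derivative with
respect to $\tau$ at this point. Note that $P,P_0,f_0$ lie in $1+t\Zf[[t]]$.
\end{Num}

\begin{Lem}\label{Cartier}
For every $r\ge1$, the coefficient of $t^{5^r}$ in
$\mathcal V=\dot Pf_0'^2+(I/P)\dot{\ }f_0^2$ is a unit in $\Zf$.

\proof
We compute modulo $5$, where
\[
D_0=1-t-2t^2,\quad D_0'=t^2-t,\quad\dot D=t+t^2,\quad I_0=2t+t^2,\quad
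\dot I=2t^2 .
\]
Put $W=V_0/P_0=\sum W_nt^n$. By \eqref{Lucas} we have $f_0'/f_0=D_0'/(2D_0)$ and
$W(t)=D_0^3W(t^5)$. Therefore
\[
\mathcal V=2\bigl(\dot DD_0'^2D_0+t^2D_0^3+I_0\dot DD_0^2\bigr)W(t^5).
\]
The polynomial in brackets involves only $t^2,\dots,t^8$, and its coefficient
of $t^5$ is $-2+11-3=1$. So the coefficient of $t^{5m}$ in $\mathcal V$ is
$2W_{m-1}$. The polynomial $D_0^3$ has degree $6$ and its coefficient of $t^4$
is $1$, so $W_{5m-1}=W_{m-1}$. Hence the coefficient in question is $2$.
\qed
\end{Lem}

\begin{Num}
\emph{Proof of Proposition \ref{Arith}.}
Suppose that $\epsilon=\tau+\frac43\ne0$, and put $m=\nu(\epsilon)$. By Lemma
\ref{Mod5}, $m\ge1$. Choose $r$ with $2r-1\le m\le2r$, and put $k=5^r$. Write
$f=f_0z$, with $z=\sum z_nt^n$, and consider the Wronskian
$\Omega=Pf'f_0-P_0f_0'f=\sum\Omega_nt^n$. It satisfies
\begin{align}
\Omega'&=(P-P_0)f'f_0'+(I/P-I_0/P_0)ff_0,\label{W1}\\
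Pf_0^2\,z'&=\Omega-(P-P_0)f_0f_0'z.\label{W2}
\end{align}
The two differences in brackets lie in $\epsilon t\Zf[[t]]$.

Let $0<n<k$, and suppose that $z_1,\dots,z_{n-1}\in\Zf$. Then \eqref{W1} gives
$\nu(\Omega_j)\ge m-r+1$ for $j\le n$, and \eqref{W2} gives
\begin{equation}\label{Zn}
\nu(nz_n)\ge m-r+1,\qquad\text{whence}\qquad\nu(z_n)\ge m-2r+2\ge1 .
\end{equation}
By induction this holds for all $0<n<k$. In particular, $f\equiv f_0$ modulo
$5$ in degrees less than $k$. So the coefficient of $t^k$ in
$\Omega'/\epsilon$ is congruent to that of $\mathcal V$, which is a unit by
Lemma \ref{Cartier}. Thus $\nu(\Omega_k)=m-r$, and \eqref{W2} gives
$\nu(z_k)=m-2r\le0$. Since $V=V_0z^2$, it follows that
\begin{equation}\label{Last}
\nu\bigl(k(v_k-s_k)\bigr)=m-r .
\end{equation}

On the other hand, let $\zeta_n$ be the coefficient of $t^n$ in $z^2$. By
\eqref{Zn} and $(z^2)'=2zz'$, we have $\nu(n\zeta_n)\ge m-r+1$ for $0<n<k$. By
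\ref{Coop}, $\nu(s_{k-1-n})\ge\nu(k-n)=\nu(n)$. Hence
\[
v_{k-1}-s_{k-1}=\sum_{0<n<k}\zeta_ns_{k-1-n}
\]
has valuation at least $m-r+1$. Both sequences satisfy \eqref{Cond}, with
constants $c\equiv c_0\pmod5$, so
\[
k(v_k-s_k)=c\,(v_{k-1}-s_{k-1})+(c-c_0)s_{k-1}.
\]
The last term has valuation at least $r+1\ge m-r+1$. This contradicts
\eqref{Last}.
\qed
\end{Num}

\end{document}
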